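\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\m{Y}}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Reductive holonomy groups]{Reductive holonomy groups of complete affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study properly discontinuous groups of affine transformations. We determine
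all connected reductive linear groups with non-compact semisimple part in which
the linear holonomy of a complete affine manifold can be Zariski dense. For
semisimple groups this proves a conjecture of Smilga. For groups with center the
direct analogue of his criterion turns out to be false. We construct a second
family of proper actions, starting with an example in dimension seven, and we
show that no further holonomy groups occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite-dimensional real vector space. We write an affine
transformation of $V$ as $\ga(x)=l(\ga)x+u(\ga)$, with linear part $l(\ga)$ and
translation part $u(\ga)$. The translation by $x$ is denoted by $t_x$.

\begin{defi}
A group $\Gamma$ acting affinely on $V$ acts {\it properly}, if for each compact
set $C\subset V$ there are only finitely many $\ga\in\Gamma$ with
$\ga C\cap C\ne\emptyset$. If the action is also free, then $V/\Gamma$ is called a
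{\it complete affine manifold}, and $l(\Gamma)$ its {\it linear holonomy}.
\end{defi}

Two questions of Milnor \cite{MIL} have shaped the theory of these manifolds.
One asks whether each torsion-free virtually polycyclic group is the fundamental
group of a compact one. It leads to the existence problem for affine and Novikov
structures on Lie algebras, and was answered negatively by Benoist \cite{BEN};
see \cite{BDV}, \cite{BUR} for further results. The other asks whether a group
acting properly must be virtually polycyclic. Margulis \cite{MAR} showed that it
need not be: free groups act properly on $\R^3$, with linear part Zariski dense in
$\SO(2,1)$. The problem then became to find all linear groups for which this
happens. Abels, Margulis and Soifer \cite{AMS} solved it for the groups
$\SO(p,q)$. Smilga \cite{SM1} gave a sufficient condition for irreducible
representations of semisimple groups. He conjectured that it is also necessary,
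and proved this under additional assumptions on the group and the representation
\cite{SM2}. For a survey see \cite{DDGS}.

We solve the problem for all reductive groups. Let $L\subset \GL(V)$ be the
identity component of a reductive real algebraic group. Then $L=SZ$, where
$S=[L,L]$ is semisimple and $Z$ is the identity component of the center.
If $S$ is compact, then every discrete subgroup of $L\ltimes V$ is virtually
polycyclic, so we assume that $S$ is not compact. Fix an Iwasawa decomposition
$S=KAN$. Let $M$ be the centralizer of $A$ in $K$, and let $w_0\in K$ represent the
longest element of the restricted Weyl group. It acts as an involution on the
space $V^{MA}$ of $MA$-fixed vectors.

\begin{defi}
For a character $\chi\colon Z\to\R_{>0}$ let $V_\chi$ be the subspace on which $Z$
acts by $\chi$. We call $\chi$ {\it odd}, if $V_\chi$ contains a vector $v\neq 0$
which is fixed by $MA$ and satisfies $w_0v=-v$.
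\end{defi}

We extend such characters to $L$, trivially on $S$, and then to $L\ltimes V$.

\begin{thm}\label{main}
The following statements are equivalent.
\begin{enumerate}
\item Some subgroup of $L\ltimes V$, whose linear part is Zariski dense in $L$, acts
properly on $V$.
\item Some finitely generated free Zariski dense subgroup of $L\ltimes V$ acts
properly on $V$.
\item At least one of the following conditions holds:
\begin{itemize}
\item[(a)] the trivial character is odd;
\item[(b)] $V^L\ne 0$, and there are non-trivial odd characters $\chi,\chi'$ such
that $\chi'\ne\chi^c$ for all real $c>0$.
\end{itemize}
\end{enumerate}
\end{thm}

For $Z=1$ we obtain Smilga's conjecture, also for reducible representations.

\begin{cor}
Let $S\subset\GL(V)$ be connected, semisimple and non-compact. There is a complete
affine manifold whose linear holonomy is a Zariski dense subgroup of $S$ if and
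only if $w_0$ acts non-trivially on $V^{MA}$.
\end{cor}

Case (b) appears to be new. It rests on the fact that, in a Zariski dense group,
a translation cocycle can be the logarithm of a character. We do not treat linear
parts which are not completely reducible, and the Auslander conjecture on compact
quotients is not settled here.

The invariant used below, and the principle that opposite signs prevent
properness, go back to Margulis; the vector valued form is Smilga's. The cone in
section~2 is modelled on the limit cone of Benoist \cite{BE2}. Convexity and
non-empty interior for cones of this kind have been studied by Kassel and Smilga
and by Sambarino, see \cite{SAM}. We prove the version which we need. The sums along
words in sections~2 and~5 follow ideas of \cite{GLM} and \cite{DGK}. The main
step is in section~3. Instead of cancelling the invariants of a few fixed elements
against each other, we build arbitrarily long words one factor at a time, each
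factor correcting the displacement accumulated so far.

\section{Margulis invariants of Zariski dense groups}

In this section and the next, $V$ is any finite-dimensional $S$-module,
$G=S\ltimes V$, and $\Lambda$ is a Zariski dense subgroup of $G$. We choose an inner
product on $V$ for which $K$ is orthogonal and $A$ is symmetric. Put
$V^0=V^A$ and $E=V^{MA}$, and let $\pi\colon V\to E$ be the orthogonal projection.
It is $MA$-invariant and commutes with $w_0$. Roots and weights are taken with
respect to the Lie algebra $\La$ of $A$. Denote by $\La^{++}$ the open Weyl chamber, and put
$P=MAN$ and $N^-=w_0Nw_0^{-1}$.

A pair of flags $\xi\in (S/P)^2$ is {\it transverse} if $\xi=k(P,w_0P)$ for some
$k\in S$. Here $k$ is unique up to $MA$. So $\pi_\xi=\pi\circ k^{-1}$ is well defined,
depends smoothly on $\xi$, and satisfies $\pi_{s\xi}(sx)=\pi_\xi(x)$ for $s\in S$.
Elements of $G$ act on flags through their linear part.

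An element $h\in G$ is {\it loxodromic} if $l(h)=km e^{\la(h)}k^{-1}$ with $k\in S$,
$m\in M$ and $\la(h)\in\La^{++}$. Its attracting and repelling flags are
$\xi(h)=(h^+,h^-)=k(P,w_0P)$, and its {\it Margulis invariant} is
\[
\mu(h)=\pi_{\xi(h)}(u(h))\in E.
\]
Both $\la$ and $\mu$ are invariant under conjugation in $G$. Both are multiplied by $n$
when $h$ is replaced by $h^n$, $n\geq1$. Since $\xi(h^{-1})=kw_0(P,w_0P)$ we have
\begin{equation}\label{inverse}
\mu(h^{-1})=-w_0\,\mu(h).
\end{equation}
We use the following known facts on linear parts, see \cite{BE2} and
\cite[Chapters 6 and 7]{BQ}.
\begin{itemize}
\item[(B1)] The vectors $\la(h)$, for loxodromic $h\in\Lambda$, are not contained in a
finite union of linear hyperplanes of $\La$.
\item[(B2)] Let $l(g)\in M\exp\La^{++}$ and $l(s)\in N^-MaN$, with $a\in A$. Then
$g^ns$ is loxodromic for large $n$, and $\la(g^ns)-n\la(g)\to\log a$. Moreover
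$\xi(g^ns)\to(g^+,s^{-1}g^-)$, and the first flag converges exponentially fast.
\item[(B3)] Let $g,h$ be loxodromic, with $(g^+,h^-)$ and $(h^+,g^-)$ transverse.
Then $g^nh^n$ is loxodromic for large $n$, we have $\xi(g^nh^n)\to(g^+,h^-)$, and
$\la(g^nh^n)/n\to\la(g)+\la(h)$.
\end{itemize}

Let $\CD\subset\La\times E$ be the closure of the union of the rays through the points
$(\la(h),\mu(h))$, where $h$ runs over the loxodromic elements of $\Lambda$.

\begin{lem}\label{convex}
The cone $\CD$ is convex.
\end{lem}

\begin{proof}
Since we may pass to powers, it suffices to show that
$(\la(g)+\la(h),\mu(g)+\mu(h))\in\CD$ for loxodromic $g,h\in\Lambda$. By Zariski density
we may conjugate $h$ in $\Lambda$ so that (B3) applies. For $\ga_n=g^nh^n$ and
$\ga_n'=h^ng^n=g^{-n}\ga_ng^n$, expanding $u(\ga_n)$ gives
\[
\mu(\ga_n)=\sum_{j=0}^{n-1}\pi_{g^{-j}\xi(\ga_n)}(u(g))
+\sum_{j=0}^{n-1}\pi_{h^{-j}\xi(\ga'_n)}(u(h)).
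\]
We have $g^{-j}\xi(\ga_n)=(g^{n-j}(\ga_n')^+,\,g^{-j}\ga_n^-)$, where $(\ga_n')^+\to h^+$
and $\ga_n^-\to h^-$. These pairs therefore stay in a compact set of transverse pairs,
and tend to $\xi(g)$ as $\min(j,n-j)\to\infty$. So the first sum is $n\mu(g)+o(n)$.
In the same way the second one is $n\mu(h)+o(n)$.
\end{proof}

A {\it type} is a connected component $\sigma$ of the complement in $\La^{++}$ of
the kernels of the non-zero weights of $V$. We say that $h$ has type $\sigma$ if
it is loxodromic and $\la(h)\in\sigma$. Given $\sigma$, write $V=V^-\oplus V^0\oplus V^+$ according
to the signs of the weights on $\sigma$, and put
\[
Q^-=N^-\ltimes V^-,\qquad Q^0=MA\ltimes V^0,\qquad Q^+=N\ltimes V^+ .
\]
The group $Q^0$ normalizes the unipotent groups $Q^{\pm}$. The set
$\Omega=Q^-Q^0Q^+$ consists of all $s\in G$ with $l(s)\in N^-MAN$, so it is Zariski open.
Each $s\in\Omega$ has a unique factorization
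\[
s=q^-(s)\,q^0(s)\,q^+(s),
\]
and the three factors are rational functions of $s$.

Every element of type $\sigma$ is conjugate in $G$ to a {\it normal form}
\begin{equation}\label{normal}
g=t_v\,m\,e^{\la},\qquad \la\in\sigma,\; m\in M,\; v\in V^0,\; mv=v.
\end{equation}
Indeed, $1-me^{\la}$ is invertible on the orthogonal complement of the fixed space of $m$ in
$V^0$. For such $g$ we have $\mu(g)=\pi(v)$. The eigenvalues of $\Ad(g)$ on the
Lie algebra of $Q^-$, and those of $\Ad(g^{-1})$ on the Lie algebra of $Q^+$, have
modulus less than $1$.

We want to show that there is no linear relation between $\la$ and $\mu$. Zariski
density does not apply directly, because $\la$ involves logarithms. We use the
following lemma.

\begin{lem}\label{analytic}
Let $B\in\GL(\R^d)$ have spectral radius less than $1$, let $Y\subset\R^d$ be Zariski
dense, and let $\Phi$ be real analytic near $0$. Suppose that for each $y\in Y$ we have
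$\Phi(B^ny)=0$ for all large $n$. Then $\Phi$ vanishes near $0$.
\end{lem}

\begin{proof}
Write $B=e^{-H}B_1$, where $H$ is diagonalizable with positive eigenvalues and commutes
with $B_1$, and the eigenvalues of $B_1$ have modulus $1$. Group the Taylor series
of $\Phi$ into polynomials $\Phi_r$ with $\Phi_r(e^{-tH}y)=e^{-rt}\Phi_r(y)$. The numbers
$r\geq 0$ form a discrete set. Suppose that $r$ is minimal with $\Phi_r\ne0$.
As $B_1^ny$ grows at most polynomially, $e^{rn}\Phi(B^ny)-\Phi_r(B_1^ny)$ tends to $0$.
So $\Phi_r(B_1^ny)\to0$ for $y\in Y$. This sequence is a linear combination of
sequences $n^j\zeta^n$ with $|\zeta|=1$, hence it vanishes identically. Taking $n=0$ we see
that $\Phi_r$ vanishes on $Y$, a contradiction.
\end{proof}

\begin{prop}\label{interior}
The cone $\CD$ has non-empty interior in $\La\times E$.
\end{prop}

\begin{proof}
Let $\phi\in\La^*$ and $\ell\in E^*$ satisfy $\phi(\la(h))+\ell(\mu(h))=0$ for all
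loxodromic $h\in\Lambda$. By lemma \ref{convex} it is enough to show that $\phi=0$ and $\ell=0$.
By (B1) some $g\in\Lambda$ has a type. After conjugating $\Lambda$ we may assume that $g$
is in normal form \eqref{normal}. Define a homomorphism $f\colon Q^0\to\R$ and an analytic
function $F$ on $\Omega$ by
\[
f(t_xma)=\phi(\log a)+\ell(\pi x),\qquad F=f\circ q^0 .
\]
Let $s\in\Lambda\cap\Omega$. Then
\[
\mu(g^ns)=\pi_{\xi(g^ns)}(nv)+\pi_{\xi(sg^n)}(u(s)).
\]
Since $Nv\subset v+V^+$, we have $\pi_\xi(v)=\mu(g)$ for every transverse pair $\xi$ with
first flag $g^+$. By (B2) the first term is thus $n\mu(g)+o(1)$. The second one tends to
$\pi_{(sg^+,g^-)}(u(s))=\pi(u(q^0(s)))$. Apply our relation to $g^ns$ and to $g$, and
let $n\to\infty$. We obtain $F(s)=0$.

Now let $s,t\in\Lambda\cap\Omega$. If $q^+(s)q^-(t)\in\Omega$, then $st\in\Omega$ and
\[
F(st)=F(s)+F(q^+(s)q^-(t))+F(t),
\]
so that $F(q^+(s)q^-(t))=0$. Replacing $s,t$ by $sg^n,g^nt$ gives, for large $n$,
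\[
F\bigl(g^{-n}q^+(s)g^n\cdot g^nq^-(t)g^{-n}\bigr)=0 .
\]
The pairs $(q^+(s),q^-(t))$ are Zariski dense in $Q^+\times Q^-$. Lemma \ref{analytic},
applied in exponential coordinates, shows that $F(q^+q^-)=0$ for all $q^{\pm}\in Q^\pm$ near $1$.

For a positive root $\alpha$ take an $\mathfrak{sl}_2$-triple
$(X_\alpha,H_\alpha,X_{-\alpha})$ with $H_\alpha\in\La$. A computation with $2\times2$
matrices gives
\[
F(\exp(tX_\alpha)\exp(tX_{-\alpha}))=\phi(H_\alpha)\log(1+t^2).
\]
The $H_\alpha$ span $\La$, so $\phi=0$. Then $F$ is a rational function vanishing on
$\Lambda\cap\Omega$. Hence $F=0$, and $\ell=0$.
\end{proof}

\section{Controlling the neutral directions}

We fix a submodule $W\subset V$ and a type $\sigma$, and assume the following:
\begin{itemize}
\item[($*$)] The group $\Lambda$ contains an element of type $\sigma$. For each non-zero
$e\in E\cap W$ it contains an element $h$ of type $\sigma$ with $\langle e,\mu(h)\rangle<0$.
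\end{itemize}
Conjugating $\Lambda$, we may assume that it contains a normal form
$g=t_{v_g}m_ge^{\la(g)}$ of type $\sigma$. Put $W^0=W\cap V^0$.

We describe points of $V$ by their coordinates in a moving frame $k\in K$.
For $\ga\in G$ write $l(\ga)k=k'e^{\ka}n$ with $k'\in K$, $\ka\in\La$ and $n\in N$. Then
\begin{equation}\label{frame}
\ga(k\zeta)=k'\zeta',\qquad \zeta'=e^{\ka}n\,\zeta+k'^{-1}u(\ga).
\end{equation}
The group $AN$ preserves $V^+$ and $V^0\oplus V^+$, and acts trivially on their quotient.
So \eqref{frame} defines an action of $G$ on $\CY=K\times V^-$, and an action on
$\CY\times V^0$ of the form
\[
\ga(p,x)=(\ga p,\;x+D(\ga,p)).
\]
The functions $D(\ga,p)$ and $\ka=\ka(\ga,p)$ are continuous additive cocycles.
The map $(k,y,x)\mapsto kt_{y+x}$ identifies $\CY\times V^0$ with $G/AQ^+$.
In particular $M\ltimes V^0$ acts on the right, commuting with $G$, by
\[
(k,y,x)\cdot mt_{x'}=(km,\;m^{-1}y,\;m^{-1}x+x').
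\]
Put $o=(1,0)\in\CY$, and let $\CY'\subset\CY$ be the open set where $k\in N^-MAN$.
For each $p\in\CY$ there is an $s\in\Lambda$ with $sp\in\CY'$, by Zariski density.
If $p\in\CY'$, then $(p,0)$ is represented by a unique element
$q\,m(p)\,t_{x(p)}$ with $q\in Q^-$, $m(p)\in M$ and $x(p)\in V^0$.
These functions are continuous. They satisfy $m(p\cdot m')=m(p)m'$, and $x(p)=0$ for $p\in Mo$.

\begin{lem}\label{powers}
Let $h=t_vm_he^{\la}$ be a normal form of type $\sigma$. Uniformly for $p$ in compact
subsets of $\CY'$, the distance between $h^np$ and $m_h^nm(p)o$ tends to $0$, and
\[
D(h^n,p)=n\,m(p)^{-1}v+x(p)+o(1),\qquad \ka(h^n,p)=n\la+O(1).
\]
\end{lem}

\begin{proof}
The point $h^n(p,0)$ is represented by
\[
(h^nqh^{-n})\cdot m_h^n\,m(p)\;t_{x(p)+n\,m(p)^{-1}v},
\]
and $h^nqh^{-n}\to1$. The translation acts on the right, so it merely adds to the last
coordinate. This gives the first two claims. If $k\in N^-MaN$, the same computation
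with linear parts gives $\ka(h^n,p)=n\la+\log a+o(1)$.
\end{proof}

Next we show that frames can be rotated. For $p\in\CY$ put
\[
M(p)=\{m\in M\mid mo\in\overline{\Lambda p}\}.
\]

\begin{lem}\label{rotate}
For every $p\in\CY$, the set $M(p)$ and the group $M$ have the same image in $\GL(V^0)$.
\end{lem}

\begin{proof}
The right action shows that $M(o)M(p)\subset M(p)$. So $M(o)$ is a closed subsemigroup
of a compact group, hence a compact group. There are arbitrarily large $n$ with
$m_g^n$ arbitrarily close to $1$. By lemma \ref{powers} we thus have
$m(sp)\in M(p)$ whenever $s\in\Lambda$ and $sp\in\CY'$. In particular $M(p)\ne\emptyset$, and it
suffices to treat $p=o$. For $s\in\Omega$, the element $m(so)$ acts on $V^0$ as the
linear part of $q^0(s)$, which is a rational function of $s$. Since compact
linear groups are Zariski closed, and $\Lambda$ is Zariski dense, the claim follows.
\end{proof}

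For $T>0$ we call $b\in\La$ {\it $T$-deep}, if $\om(b)>T$ for every positive root
$\om$ and for every weight $\om$ of $V^+$. Put
\[
\CY_1=\{(k,y)\in\CY\mid |y|<1\}.
\]

\begin{lem}\label{step}
Let $p\in\CY$, $T>0$ and $0\ne e\in W^0$. There is a $w\in\Lambda$ such that
$wp\in\CY_1$, the vector $\ka(w,p)$ is $T$-deep, and $\langle e,D(w,p)\rangle<0$.
\end{lem}

\begin{proof}
Write each $h\in\Lambda$ of type $\sigma$ as $h=c\,h_0\,c^{-1}$, where $c\in G$ and $h_0$ is a
normal form with translation part $v_h$. For $h=g$ take $c=1$.

\medskip
{\it Case 1: we have $\langle e,m^{-1}v_h\rangle<0$ for some such $h$ and some $m\in M$.}
Choose $s\in\Lambda$ with $c^{-1}so\in\CY'$. For $m'\in M(p)$ the point $sm'o$ lies in
$\overline{\Lambda p}$, and $m(c^{-1}sm'o)=m(c^{-1}so)m'$. By lemma \ref{rotate} and
continuity, there is a point $p'=w_1p$, with $w_1\in\Lambda$, such that
\[
c^{-1}p'\in\CY',\qquad \delta:=-\langle e,\,m(c^{-1}p')^{-1}v_h\rangle>0 .
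\]
By lemma \ref{powers} the points $h^np'$ approach the compact set $cMo$. Choose
$s'\in\Lambda$ with $s'cMo\subset\CY'$, and then $j$ with $g^js'cMo\subset\CY_1$.
Put $w=g^js'h^nw_1$. For large $n$ we have $wp\in\CY_1$, and the cocycle property gives
\[
\langle e,D(w,p)\rangle=-n\delta+O(1),\qquad \ka(w,p)=n\la(h)+O(1).
\]
So $w$ is as required when $n$ is large.

\medskip
{\it Case 2: we have $\langle e,m^{-1}v_h\rangle\ge0$ for all $h$ and $m$.}
Averaging over $M$ gives $\langle\pi e,\mu(h)\rangle\ge0$ for all $h$, so $\pi e=0$ by ($*$).
Hence these non-negative functions on $M$ have mean zero, and so they vanish.
Let $U$ be the span of $Me$. Then $U^M=0$, and $v_g$ is orthogonal to $U$.

Projecting $D$ to $U$ we get an action of $G$ on $\CY\times U$, which commutes with
the right action of $M\ltimes U$. Therefore
\[
\CS=\{\beta\in M\ltimes U\mid (o,0)\cdot\beta\in\overline{\Lambda(o,0)}\}
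\]
is a semigroup. Let $s\in\Lambda\cap\Omega$, and apply lemma \ref{powers} to $g^ns(o,0)$,
along a sequence with $m_g^n\to1$. The linear term has no component in $U$. So $\CS$ contains an element which acts on $U$
as the isometry induced by $q^0(s)$. It follows that $\CS$ and $M\ltimes U$ have the same
Zariski closure in the isometry group of $U$. In particular the linear parts of $\CS$ are dense in the
compact group $M|_U$.

Let $C\subset U$ be the closed convex hull of the points $\beta^{-1}(0)$, $\beta\in\CS$.
We claim that $C=U$. We have $\beta^{-1}C\subset C$ for $\beta\in\CS$, so the recession cone $U_1$ of $C$ is
$M$-invariant. Each $M$-orbit in $U$ has barycenter $0$, so $U_1$ is a linear
subspace. Then $C/U_1$ is compact. An isometry mapping a compact set into itself
maps it onto itself, so $\CS$ fixes the circumcenter of $C/U_1$. By Zariski density
all translations fix this point too. Hence $U_1=U$, which proves the claim.
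Since $(mt_x)^{-1}(0)=-x$, each non-zero linear form on $U$ is unbounded
below on the set $\{x\mid mt_x\in\CS\text{ for some }m\}$.

By lemma \ref{powers} again, $\overline{\Lambda(p,0)}$ contains a point
$(o,0)\cdot m_0t_{x_0}$. It then contains
\[
(o,0)\cdot mt_x\cdot m_0t_{x_0}=(mm_0o,\;m_0^{-1}x+x_0)
\]
for all $mt_x\in\CS$. So we find $w_1\in\Lambda$ with $\langle e,D(w_1,p)\rangle<-1$ and
with $w_1p$ as close to $Mo$ as we like. We may thus assume that $w_1p\in\CY'$ and
$|\langle e,x(w_1p)\rangle|<1/2$. By lemma \ref{powers}, the element $w=g^nw_1$ is as
required for large $n$.
\end{proof}

Projecting $D$ to $W^0$, we let $G$ act on $\CY\times W^0$. Denote by $B_R$ the closed ball
of radius $R$ about $0$ in $W^0$.

\begin{prop}\label{return}
Assume $(*)$. For each $T>0$ there is an $R>0$ with the following property. For every compact
set $C\subset\CY\times W^0$ there is a finite set $F\subset\Lambda$, such that for each
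$(p,x)\in C$ some $w\in F$ satisfies
\[
w(p,x)\in\CY_1\times B_R\quad\text{and}\quad \ka(w,p)\text{ is $T$-deep}.
\]
\end{prop}

\begin{proof}
The conditions in lemma \ref{step} are open in $(p,e)$. By compactness there are a
finite set $F_1\subset\Lambda$ and an $\ep>0$ such that, for $p\in\overline{\CY_1}$ and $|e|=1$,
the element $w$ can be taken in $F_1$, with $\langle e,D(w,p)\rangle\le-\ep$.
Let $b$ be a bound for $|D|$ on $F_1\times\overline{\CY_1}$, and put $R=(b^2+1)/(2\ep)$.
If $p\in\CY_1$ and $|x|>R$, apply this with $e=x/|x|$. The new point $(p',x')$
satisfies $p'\in\CY_1$ and
\[
|x'|^2\le|x|^2-2\ep|x|+b^2\le|x|^2-1.
\]
Now let $C$ be given. For $p\in\CY$ choose $s\in\Lambda$ with $sp\in\CY'$. For large $n$ we
have $g^nsp\in\CY_1$, and $\ka(g^ns,p)$ is $T$-deep. By compactness, finitely many such
elements suffice to move each point of $C$ into a bounded subset of $\CY_1\times W^0$.
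A bounded number of steps from $F_1$ then moves it into $\CY_1\times B_R$.
Finally, a sum of $T$-deep vectors is $T$-deep.
\end{proof}

\section{The non-existence of proper affine actions}

We return to the notation of the introduction, and prove that (1) implies (3) in
theorem \ref{main}.

\begin{prop}
Suppose that neither {\rm (a)} nor {\rm (b)} holds. Then no subgroup $\Gamma\subset L\ltimes V$ with
Zariski dense linear part acts properly on $V$.
\end{prop}

\begin{proof}
{\it Step 1: reduction.} The translations in the Zariski closure of $\Gamma$ form a
submodule $V'$. By the existence and conjugacy of Levi subgroups \cite{MOS} we may
change the origin so that $\Gamma$ is a Zariski dense subgroup of $L\ltimes V'$.
Conditions (a) and (b) also fail for $V'$, and it is enough to show that the action on $V'$
is not proper. So we assume that $V'=V$. We will not use that $L$ acts
faithfully.

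The trivial character is not odd. So we have a decomposition of $L$-modules, which we
may take to be orthogonal,
\[
V=V^L\oplus W\oplus W',\qquad W'=\bigoplus_{\chi\text{ odd}}V_\chi .
\]
The commutator subgroup $\Lambda=[\Gamma,\Gamma]$ acts trivially on $V^L$. It is Zariski
dense in the commutator subgroup $S\ltimes(W\oplus W')$ of $L\ltimes V$. We apply sections 2 and 3 to
$\Lambda$ and the module $W\oplus W'$. The symbols $E,V^0,V^\pm$ now refer to this module.

\medskip
{\it Step 2: there is a type satisfying $(*)$.} Let $\mu_W$ be the component of $\mu$ in $E\cap W$.
Consider the closed convex cone of all linear forms $\ell$ on $E\cap W$ with $\ell(\mu_W(h))\ge0$ for all
loxodromic $h\in\Lambda$. By proposition \ref{interior} it contains no line. We claim that it is zero.

If $\ga\in\Gamma$ has linear part $sz$, with $s\in S$ and $z\in Z$, then
$\mu(\ga h\ga^{-1})=z\mu(h)$. The elements $z$ arising in this way form a Zariski dense
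subgroup of $Z$. Our cone is invariant under them, and also under $-w_0$ by \eqref{inverse}.
All these maps commute. If the cone is not zero, it contains a common
eigenvector $\ell$, with positive eigenvalues. Indeed, each map has an eigenvector in the cone by
Brouwer's theorem, and we may intersect the cone with the eigenspace and repeat.
Since $w_0$ is an involution on $E$, we get $\ell\circ w_0=-\ell$. By Zariski density
$\ell\circ z=\chi(z)\ell$ for all $z\in Z$, where $\chi>0$ because $Z$ is connected. By complete reducibility
$E\cap W\cap V_\chi$ contains a vector $v\ne0$ with $w_0v=-v$. So $\chi$ is odd and
$v\in W\cap W'$. This contradiction proves the claim.

It follows that the convex cone $\CD$ projects onto $E\cap W$, and so does its interior.
Hence there is an interior point $(a,v)$ of $\CD$ such that $v$ has no component in $W$.
Moving $a$ slightly, we may assume that it lies in a type $\sigma$. For $e\in E\cap W$ and small
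$\ep>0$ the point $(a,v-\ep e)$ lies in $\CD$. So it is a limit of positive multiples of points
$(\la(h),\mu(h))$. This gives $(*)$.

\medskip
{\it Step 3: construction of long words.} Choose $\ga_0\in\Gamma$ with $\chi(\ga_0)\ne1$
for all odd $\chi$, and write $l(\ga_0)=s_0z_0$ with $s_0\in S$ and $z_0\in Z$. If $V^L\ne0$, then
all odd characters are positive powers of each other, because (b) fails. In this case we may
assume that $\chi(\ga_0)>1$ for all of them. Fix $n\ge1$, and define signs
$\ep_1,\ldots,\ep_{2n}$ as follows:
\begin{itemize}
\item if $V^L=0$, then all $\ep_j$ are $1$;
\item if $V^L\neq0$, then $\ep_j=1$ for $j\le n$ and $\ep_j=-1$ for $j>n$.
\end{itemize}
Formula \eqref{frame} extends to $\ga_0^{\pm1}$: we take the Iwasawa decomposition of
$s_0^{\pm1}k$, and multiply $e^\ka n$ by $z_0^{\pm1}$. In this way $\ga_0^{\pm1}$
acts continuously on $\CY\times W^0$. Choose $T$ so large that the following holds for
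both signs, all $k\in K$, and all $T$-deep $b$. If $\ka=b+\ka(s_0^{\pm1},k)$, then
$\alpha(\ka)\geq1$ for each positive root $\alpha$, and the inverse of $z_0^{\pm1}e^\ka$ has norm at
most $1/2$ on $V^+$. Take $R$ from proposition \ref{return}, and let $F$ be the finite set
belonging to
\[
C=\ga_0(\overline{\CY_1}\times B_R)\cup\ga_0^{-1}(\overline{\CY_1}\times B_R).
\]
Starting at $(o,0)$, we can now choose successively elements
$\ga_j=f_j\ga_0^{\ep_j}$, with $f_j\in F$, so that all points $\ga_j\cdots\ga_1(o,0)$ lie in
$\CY_1\times B_R$, and so that each $f_j$ contributes a $T$-deep vector. Let
$k_0=1,k_1,\ldots,k_{2n}$ be the frames of these points. In these frames $\ga_j$ acts on $W\oplus W'$ by
\begin{equation}\label{rec}
\zeta_j=z_0^{\ep_j}e^{\ka_j}n_j\,\zeta_{j-1}+b_j .
\end{equation}
Here $\ka_j\in\La$, $n_j\in N$ and $b_j$ are bounded. In the rest of the proof
``bounded'' means bounded independently of $j$ and $n$.

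\medskip
{\it Step 4: the recursion \eqref{rec} has a bounded solution.} For the components
in $V^-$ and $W^0$ take those of the points just constructed. They are bounded, and their
equations involve no other components.

For an odd $\chi$, the component in $V^0\cap V_\chi$ must satisfy
\[
x_j=\chi(\ga_0)^{\ep_j}x_{j-1}+d_j ,
\]
where $d_j$ is bounded and already determined. Suppose that $V^L=0$. If $\chi(\ga_0)<1$ we
put $x_0=0$, and if $\chi(\ga_0)>1$ we put $x_{2n}=0$. If $V^L\ne0$ we put $x_n=0$, and solve
backwards and forwards from there. In all cases we iterate uniform contractions, so
the $x_j$ are bounded.

Finally, order the weights of $V^+$ by their values at a point of $\sigma$, and treat
them in increasing order. The component of weight $\om$ must satisfy
$x_j=z_0^{\ep_j}e^{\om(\ka_j)}x_{j-1}+d_j$, where $d_j$ depends only on $b_j,\ka_j,n_j$ and on components
of lower weight. So $d_j$ is bounded. We put $x_{2n}=0$ and solve backwards. By the
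choice of $T$ the solution is bounded.

\medskip
The element $\ga^{(n)}=\ga_{2n}\cdots\ga_1$ acts trivially on $V^L$, and maps $\zeta_0$ to
$k_{2n}\zeta_{2n}$. So there is one ball in $V$ which meets its image under every $\ga^{(n)}$.
Up to a central factor, the linear part of $\ga^{(n)}$ lies in $Ke^{\ka}N$, where
$\ka=\ka_1+\cdots+\ka_{2n}$. We have $\alpha(\ka)\ge2n$ for each positive root $\alpha$, and there
is such a root since $S$ is not compact. Hence infinitely many of the $\ga^{(n)}$ are distinct, and
the action is not proper.
\end{proof}

\section{Proper affine actions of free groups}

It is clear that (2) implies (1). The next result therefore completes the proof of
theorem \ref{main}. For irreducible representations of semisimple groups it is the theorem of \cite{SM1}.

\begin{prop}
If {\rm (a)} or {\rm (b)} holds, then $L\ltimes V$ contains a finitely generated free Zariski dense
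subgroup which acts properly on $V$.
\end{prop}

\begin{proof}
In case (a) we work with the character $\chi=1$. In case (b) we work with both $\chi$ and
$\chi'$, and mark the objects belonging to $\chi'$ by a prime.

Choose a unit vector $v\in V_\chi^{MA}$ with $w_0v=-v$. We take the $Z$-isotypic
components of $V$ to be orthogonal. For a transverse pair $\xi=k(P,w_0P)$ put
\[
v_\xi=kv,\qquad \ell_\xi(x)=\langle v,k^{-1}x\rangle .
\]
Then $\ell_\xi(v_\xi)=1$, and $\ell_{r\xi}(rx)=\chi(r)\ell_\xi(x)$ for $r\in L$.
The form $\ell_\xi$ vanishes on $V^L$ and on the other $Z$-isotypic components. Exchanging the two
flags of $\xi$ changes the sign of $v_\xi$.

\medskip
{\it The linear parts.} Fix $d>2\dim V$. Choose loxodromic elements $g_1,\ldots,g_d$ of $S$ whose
$2d$ attracting and repelling flags are pairwise transverse. Let $a,b$ run over
$\pm1,\ldots,\pm d$. Put $g_{-i}=g_i^{-1}$ and $v_a=v_{\xi(g_a)}$, so that $v_{-a}=-v_a$.
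Choose compact neighbourhoods $O_a$ of $g_a^+$, so small that $O_a\times O_b$ consists of
transverse pairs for $a\ne b$, and that
\[
\ell_\xi(v_a)>1/2\quad\text{for }\xi\in O_a\times O_{-a}.
\]
In case (b) we require the same for $\chi'$. Choose $N_0$ such that $g_a^{N_0}$ maps $O_b$
into the interior of $O_a$ whenever $b\ne-a$. These conditions are open in the $g_i$.
A generic tuple in $S$ generates a Zariski dense subgroup, since some pair does
\cite{TIT}. So after a perturbation the $g_i^{2N_0}$ generate a Zariski dense subgroup of $S$.

Let $z_1$ and $z_2$ generate Zariski dense subgroups of the split part and of the
compact part of $Z$ respectively, and put $z_i=1$ for $i>2$. In case (b), the non-zero linear forms $\log\chi$ and
$\log\chi'$ are not positive multiples of each other. So we can also arrange that
$\chi(z_1)>1>\chi'(z_1)$. Put $r_i=g_i^{2N_0}z_i$ and $r_{-i}=r_i^{-1}$. The $r_i$ generate a
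subgroup which is Zariski dense in $L/Z$ and in $L/S$, and hence in $L$.

Let $\eta\in O_b$ with $b\ne-a$, and let $\theta\in O_{b_1}$ with $b_1\ne a$. Since $g_a$ fixes
$v_a$, we have
\begin{equation}\label{positive}
\ell_{(r_a\eta,\,\theta)}(v_a)=\ell_{(g_a^{N_0}\eta,\;g_a^{-N_0}\theta)}(v_a)>1/2 .
\end{equation}

\medskip
{\it The translation parts.} Let $V=V^L\oplus V_*$ as $L$-modules. Define
$\ga_i(x)=r_ix+\tau_i+u_i$ and $\ga_{-i}=\ga_i^{-1}$. Here the $\tau_i$ span $V^L$.
The vector $u_i\in V_*$ is close to $v_i$ in case (a), and close to $v_i+v_i'$ in case (b).
In case (b) we choose the $\tau_i$ so that some $L$-invariant linear form $f$ on $V$ satisfies
$f(\tau_1)=1$ and $f(\tau_i)=0$ for $i>1$.

The component of $u(\ga_{-i})$ in $V_\chi$ is close to $\chi(z_i)^{-1}v_{-i}$. So by
\eqref{positive} and compactness there is a $c>0$ with
\begin{equation}\label{positive2}
\ell_{(r_a\eta,\,\theta)}(u(\ga_a))\ge c
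\end{equation}
for all $a,\eta,\theta$ as above. The same holds for $\chi'$ in case (b).

Let $\Gamma$ be generated by the $\ga_i$. If it is not Zariski dense in $L\ltimes V$, then
by \cite{MOS} it fixes a point in an irreducible quotient $V_1$ of $V$. The module $V_1$ is
non-trivial, since the $\tau_i$ span $V^L$. So there are a surjective $L$-map
$p\colon V_*\to V_1$ and an $x\in V_1$ with $p(u_i)=x-r_ix$ for all $i$. There are finitely
many $V_1$ up to isomorphism. The pairs $(p,x)$ depend on at most $2\dim V<d$ parameters, and each of them
imposes at least $d$ independent conditions on $(u_1,\ldots,u_d)$. Hence we can choose
the $u_i$ so that $\Gamma$ is Zariski dense.

\medskip
{\it Properness.} Let $C\subset V$ be compact. Suppose that a reduced word
$\ga=\ga_{a_n}\cdots\ga_{a_1}$ maps $x_0\in C$ into $C$. We show that $n$ is bounded in terms of
$C$. This proves that the action is proper, and also that $\Gamma$ is free on the $\ga_i$.

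Put $x_j=\ga_{a_j}x_{j-1}$. Choose $\eta_0\in O_{a_1}$ and $\theta_n\in O_{-a_n}$, and define
\[
\eta_j=r_{a_j}\eta_{j-1}\in O_{a_j},\qquad
\theta_{j-1}=r_{a_j}^{-1}\theta_j\in O_{-a_j}.
\]
Since the word is reduced, each pair $(\eta_j,\theta_j)$ lies in some $O_a\times O_b$ with $a\ne b$.
Put $y_j=\ell_{(\eta_j,\theta_j)}(x_j)$. Then $|y_0|,|y_n|\le C_1$, with $C_1$ depending only on
$C$. By \eqref{positive2} we have $y_j\ge\chi(r_{a_j})y_{j-1}+c$. With
$\rho_j=\chi(r_{a_j}\cdots r_{a_1})$ this gives
\begin{equation}\label{sum}
c\sum_{j=1}^n\rho_j^{-1}\le\rho_n^{-1}y_n-y_0\le C_1(1+\rho_n^{-1}).
\end{equation}
In case (a) all $\rho_j$ are $1$, so $n\le2C_1/c$.

In case (b), the number $f(x_n)-f(x_0)$ is bounded, and it equals the exponent sum of
$\ga_1$ in $\ga$. Hence $\rho_n^{-1}$ and $(\rho_n')^{-1}$ are bounded. By the choice of the $z_i$
there is a $\delta>0$ with $\rho_j'=\rho_j^{-\delta}$ for all $j$. Adding the inequalities \eqref{sum}
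for $\chi$ and $\chi'$, we see that
\[
\sum_{j=1}^n\bigl(\rho_j^{-1}+\rho_j^{\delta}\bigr)
\]
is bounded. Each term is at least $1$, so $n$ is bounded.
\end{proof}

\begin{ex}
Let $L=\SO_0(2,1)\times\R_{>0}$ act on $V=\R^{2,1}\oplus\R^{2,1}\oplus\R$ by
\[
(s,z)(x,y,t)=(zsx,\;z^{-1}sy,\;t).
\]
The odd characters are $z$ and $z^{-1}$, and $V^L=\R$. So (b) holds, and there is a complete
affine manifold of dimension $7$ whose linear holonomy is Zariski dense in $L$. It
carries the flat metric $2\langle x,y\rangle+t^2$ of signature $(4,3)$.
However, the centralizer of a maximal split torus of $L$ fixes only the last summand, on which
$w_0$ acts trivially. So Smilga's criterion does not extend literally to reductive groups.
Note also that no proper submodule of $V$ satisfies (a) or (b).
\end{ex}

\end{document}
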